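\documentclass[a4paper,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\m}{\mathbf m}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\Safe}{\mathrm{Safe}}
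\newcommand{\Coal}{\mathrm{Coal}}
\newcommand{\Calm}{\mathrm{Calm}}

\title{Law of large numbers and invariance principle for an infection front\\ in a moving population with unequal jump rates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Kesten--Sidoravicius model for the spread of an infection among random walks on $\Z$, when healthy and infected particles move according to different laws. For every density and every pair of centred finite-range jump kernels, the infected one being irreducible, we prove that the front has a deterministic positive speed and satisfies an invariance principle with positive variance. This settles the shape problem for unequal jump rates in dimension one. The model is not monotone. As Allasia does for random walks, we replace comparison with auxiliary fronts by coalescence with them.
\end{abstract}

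\section{Introduction}

Kesten and Sidoravicius \cite{KS05} studied the following model of contagion. Particles are placed on $\Z^d$ according to a Poisson process and perform simple random walks, at rate $\lambda_H$ while they are healthy and at rate $\lambda_I$ once they are infected. A healthy particle is infected when it shares a site with an infected one. The basic question is whether the infected region, rescaled by time, has a deterministic limit.

The answer is known in two cases. If $\lambda_H=0$, this is the frog model, whose shape theorem is due to \cite{AMP} and \cite{RS}; Gaussian fluctuations of the one-dimensional front are proved in \cite{CQR}. If $\lambda_H=\lambda_I$, linear growth is proved in \cite{KS05} and the shape theorem in \cite{KS08}. In dimension one, B\'erard and Ram\'irez \cite{BR} added a central limit theorem. They also treated $\lambda_I>\lambda_H$, but for a modified model in which every site once visited by the infection remains contagious.

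All these models are monotone: an extra infected particle can only help the infection. For $0<\lambda_H\neq\lambda_I$ this is false, since infecting a particle earlier changes where it goes. A linear upper bound holds for all rates \cite{KS05}. Linear growth for unequal rates was an open problem until the work of Dauvergne and Sly \cite{DS}. To our knowledge, the existence of a limiting speed has remained open, even on $\Z$; see \cite{KRS} for a survey of these questions.

A similar obstacle arises for random walks in dynamic random environments. The law of large numbers of \cite{BHT} relies on the fact that nearest-neighbour walks keep their order. Allasia \cite{All} extended it to finite-range walks by showing that order is not needed, provided the walk has many chances, each of probability bounded below, to merge with a suitable auxiliary path.

A similar step appears in our renewal argument for the infection front on $\Z$. We obtain a law of large numbers with a stretched-exponential rate, an invariance principle and the shape theorem, for all $\lambda_H\geqslant0$ and $\lambda_I>0$. The two kinds of particles may even have different finite-range kernels, in which case the front can jump over healthy particles. The method is one-dimensional, and we do not address the shape problem for $d\geqslant2$.

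\paragraph{Outline of the paper.}
Section \ref{s:framework} contains the model, Theorems \ref{t:main} and \ref{t:shape}, and the basic tools. In Section \ref{s:speed} we state three lemmas, derive the theorems from them, and prove the first two, which are a priori bounds on the spread of the infection. Section \ref{s:coal} proves the third, which cuts the trajectory of the front into independent pieces.

\paragraph{Conventions.}
The letters $c,C$ stand for positive constants that may vary from line to line. They depend only on the model and on parameters declared to be fixed. A quantity depending on $t$ is \emph{negligible} if it is at most $Ce^{-t^c}$. A \emph{dyadic} number is a power of $2$. All paths are right-continuous.

\section{Framework}\label{s:framework}

\subsection{Setup of the problem and main results}

Fix a density $\mu>0$, an integer $R\geqslant1$, and two jump kernels $q_H,q_I:\{-R,\dots,R\}\setminus\{0\}\to[0,\infty)$. A \emph{$q$-walk} is a continuous-time random walk that starts at $0$ and jumps by $z$ at rate $q(z)$.

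\begin{assumption}\label{a}
We have $\sum_z zq_H(z)=\sum_z zq_I(z)=0$, and the support of $q_I$ generates $\Z$.
\end{assumption}

A \emph{particle} is a pair $\pi=(w,w')$, where $w:\R\to\Z$ is its \emph{free trajectory} and $w':[0,\infty)\to\Z$ is its \emph{mark}. Let $\m$ be the $\sigma$-finite measure on particles under which $w(0)$ has the counting measure, $w-w(0)$ is a two-sided $q_H$-walk, and $w'$ is an independent $q_I$-walk. It is invariant under space-time translations of $w$.

\begin{definition}
Let $\cW$ be a set of particles defined by a measurable condition on $w$. A \emph{system on $\cW$} consists of a Poisson process $\omega$ with intensity $\mu\m|_{\cW}$ and an independent $q_I$-walk called the \emph{seed}. The seed is infected from the start. A particle of $\omega$ follows $w$ until the first time $\sigma\geqslant0$ at which it shares a site with an infected particle. From then on it is infected, and its position is $w(\sigma)+w'(t-\sigma)$. We call it \emph{healthy at time $t$} if $\sigma\geqslant t$. The \emph{front} $r_t$ is the largest position of an infected particle at time $t$.
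\end{definition}

Lemma \ref{l:upper} shows that the dynamics does not explode. We write $\PP$ for the law of the system on the set of all particles. This is the usual model, with one infected particle added at the origin.

\begin{theorem}\label{t:main}
Under Assumption \ref{a}, there are $v,\kappa\in(0,\infty)$ such that $r_t/t\to v$ $\PP$-almost surely. For each fixed $\varepsilon>0$,
\begin{equation}\label{e:dev}
\PP(|r_t-vt|\geqslant\varepsilon t)\leqslant Ce^{-t^c}.
\end{equation}
Moreover, under $\PP$, the process $\big((r_{nt}-vnt)/\sqrt n\big)_{t\geqslant0}$ converges in law, in the Skorokhod topology, to a Brownian motion of variance $\kappa^2$.
\end{theorem}

Let $v'$ be the speed for the reflected kernels $q_H(-\cdot)$, $q_I(-\cdot)$, and set $I_t^\delta=[-(v'-\delta)t,(v-\delta)t]\cap\Z$. Let $V_t$ be the set of sites visited by infected particles up to time $t$.

\begin{theorem}[Shape theorem]\label{t:shape}
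Under Assumption \ref{a}, for every $\delta>0$, $\PP$-almost surely for all large $t$, we have $I_t^{\delta}\subseteq V_t\subseteq I_t^{-\delta}$, and $I_t^\delta$ contains no healthy particle at time $t$.
\end{theorem}

\subsection{Examples}

The model of \cite{KS05} is $q_H(\pm1)=\lambda_H/2$ and $q_I(\pm1)=\lambda_I/2$; here $v'=v$. The choice $q_H=0$ gives frog models. If $q_H=q_I$ and $R\geqslant2$, the model is monotone, but the invariance principle is not covered by \cite{BR}.

\subsection{Comparison with \cite{All} and \cite{BR}}

In \cite{All}, auxiliary paths built from the same randomness are started near the walk. Favourable places, called traps, are shown to be frequent along its trajectory, and at each of them ellipticity gives a chance of at least $\gamma$ to coalesce. Our renewal argument can be described in similar terms. Our auxiliary path is the front of a smaller system, made of the leading particle and of the particles that have always stayed to the right of a line. A trap is a place from which this front outruns the line forever.

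There are two main differences. First, two fronts that meet need not stay together, because the particles behind them still interact. The cost of coalescence therefore depends on how crowded the front is. Second, the medium is modified by the front and has no mixing property that we could assume. We need a linear lower bound instead, for a one-sided initial condition. In exchange, our coalescence is permanent. It gives a renewal structure, and the upper and lower speeds of \cite{BHT,All} are not needed.

Separating past and future by a line comes from \cite{BR}; see also \cite{HHSST}, and \cite{SZ} for the general regeneration method. The estimates of \cite{BR} use monotonicity, and Lemmas \ref{l:coal} and \ref{l:gamma} are our substitute for it. Our lower bound uses two ideas that also drive \cite{DS}: unexplored particles remain Poissonian, and the fastest of many infected particles crosses a block before the healthy ones can leave it. No result of these papers is used in our proofs. When $R\geqslant2$, healthy particles left behind the front spoil the usual definition of regeneration times. We define them through infinite chains instead, in the spirit of Kuczek's break points \cite{Kuc}.

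\subsection{Tools of the proof}

\subsubsection{Standard estimates}

We use the Mecke formula and its multivariate version \cite[Chapter 4]{LP}. The former reads
\[
\bE\sum_{\pi\in\omega}f(\pi,\omega\setminus\{\pi\})=\mu\int_\cW\bE f(\pi,\omega)\,\m(d\pi),\qquad f\geqslant0 .
\]
The following bounds come from Doob's inequality and the local limit theorem.

\begin{fact}\label{f:rw}
If $W$ is a $q_H$-walk or a $q_I$-walk, then $P(\max_{s\leqslant t}|W(s)|\geqslant a)\leqslant2e^{-ca^2/t}$ for $0<a\leqslant t$. If $W$ is a $q_I$-walk, $K$ is fixed and $t$ is large, then
\begin{enumerate}[label=(\alph*),nosep]
\item $P(W(t)=y)\geqslant c/\sqrt t$ for all integers $|y|\leqslant K\sqrt t$;
\item $P(\max_{s\leqslant t}|W(s)|\leqslant t^{1/4})\leqslant e^{-c\sqrt t}$;
\item $P(W(t)\geqslant a)\geqslant e^{-Ca^2/t}$ for $\sqrt t\leqslant a\leqslant t^{2/3}$.
\end{enumerate}
\end{fact}

\subsubsection{Localization}

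The next bound is a version of the first moment estimate of \cite{KS05}.

\begin{lemma}\label{l:upper}
In any system, the probability that an infected particle leaves $(-x,x)$ by time $t$ is at most $Ce^{Ct-x}$.
\end{lemma}

\begin{proof}
Until this exit or time $t$, only the particles whose free trajectory visits $[-x,x]$ during $[0,t]$ play a role. They have finite $\m$-measure, and we discard the others. Let $Z(s)$ be the expectation of $\sum e^{X(s)}$, where $X$ runs over the positions of infected particles. It is bounded on $[0,t]$. Put $\varphi=\sum_zq_I(z)(e^z-1)\geqslant0$.

A particle added to $\omega$ is infected when its free trajectory first meets an infected particle of the original system. This happens at time $0$, at one of its own jumps, or at a jump of an infected particle. Under $\m$, each site carries mass one at each time and is entered at rate $\sum_zq_H(z)$. The Mecke formula therefore gives
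\[
Z(s)\leqslant(1+\mu)e^{\varphi s}+\mu\sum_z\big(q_H(z)+q_I(z)e^z\big)\int_0^se^{\varphi(s-u)}Z(u)\,du .
\]
By Gronwall's lemma, $Z(t)\leqslant(1+\mu)e^{Ct}$. Following the first infected particle that enters $[x,\infty)$, and using $\varphi\geqslant0$, we see that such an entrance occurs by time $t$ with probability at most $e^{-x}Z(t)$. The left side is treated by reflection.
\end{proof}

\subsubsection{Exploration}

Let $T$ be a stopping time for the natural filtration of the front. We work on $\{T<\infty\}$. Let $\cF_T$ be generated by $T$, by the trajectories up to time $T$ of the seed and of the particles with $\sigma<T$, and by the entire free trajectories of the latter. Let $\cU_T$ be the set of $\pi\in\cW$ whose free trajectory meets no infected particle during $[0,T)$. This random set is determined by $\cF_T$.

\begin{lemma}\label{l:expl}
Given $\cF_T$, the particles healthy at time $T$ form a Poisson process with intensity $\mu\m|_{\cU_T}$. The increments after $T$ of the remaining particles and of the seed are independent $q_I$-walks, independent of this Poisson process.
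\end{lemma}

\begin{proof}
For a finite set $J$ of particles, run the dynamics with $J$ and the seed only, and let $T(J)$ and $\cU(J)$ be the resulting values of $T$ and $\cU_T$. A subset $J$ of $\omega$ is the set of particles infected before $T$ if and only if two conditions hold: all of $J$ is infected before $T(J)<\infty$ in the reduced dynamics, and $\omega\setminus J\subseteq\cU(J)$. Sum over $J$ with the multivariate Mecke formula. Given $J$ and the seed, $\omega\setminus J$ is then a Poisson process conditioned to have no point outside $\cU(J)$. This is the first claim.

The pair formed by $J$ and the seed has a density with respect to $\sum_k(\mu\m|_\cW)^{\otimes k}/k!$ times the law of the seed. It equals the indicator of the first condition times $\exp(-\mu\m(\cW\setminus\cU(J)))$. It depends on the marks and the seed only through the portions used up to time $T(J)$. The second claim is thus the strong Markov property of the reduced dynamics.
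\end{proof}

\section{Limiting speed}\label{s:speed}

\subsection{Definitions and main results}

For $\alpha\in(0,1]$, let $\PP_\alpha$ be the law of the \emph{one-sided system}, which is the system on
\[
\cW_\alpha=\{\pi:\ w(s)>\alpha s\text{ for all }s\leqslant0\}.
\]
Statements involving $\bP$ hold for both $\bP=\PP$ and $\bP=\PP_\alpha$. For integers $x\geqslant0$, let $T_x=\inf\{t:r_t\geqslant x\}$. This is finite because the seed is recurrent. For integers $x<0$, put $T_x=x/\alpha$. Define
\[
\psi(y)=\frac{y^2}{\sqrt{\log y}},\qquad y\geqslant3 .
\]
This function is increasing, and $2\psi(y)\leqslant\psi(2y)\leqslant4\psi(y)$. By Fact \ref{f:rw}(c), for fixed $K\geqslant1$ and large $\ell$, a $q_I$-walk satisfies
\begin{equation}\label{e:sprint}
P\big(W(\psi(\ell)/2)\geqslant K\ell\big)\geqslant\ell^{-1/100}.
\end{equation}
Let $\ell_t$ be the largest dyadic number not exceeding $t^{1/4}$. The event of a good start is
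\[
\cE_t=\{T_{\ell_t}\leqslant\psi(\ell_t)\}.
\]

\begin{lemma}\label{l:ballistic}
There is $\alpha\in(0,1]$ such that
\begin{equation}\label{e:ballistic}
\bP\Big(\cE_t\cap\Big\{T_{\lceil4\alpha t\rceil}>t/2\ \text{ or }\min_{t\leqslant s\leqslant t+1}r_s<3\alpha t\Big\}\Big)
\end{equation}
is negligible. Moreover, $\PP(\cE_t^c)$ is negligible, and $\PP_\alpha(\cE_t\text{ holds for all large }t)>0$.
\end{lemma}

From now on $\alpha$ has this value, except while it is being chosen in Section \ref{ss:lower}. The second lemma says that one cannot hide for long behind the front.

\begin{lemma}\label{l:hide}
Fix $\varepsilon\in(0,1/2]$ and put $t_j=(1-\varepsilon/2)t+j\sqrt t$. Let $\mathcal J$ be a set of at least $\varepsilon\sqrt t/5$ integers $j\geqslant1$ with $t_j<t$. Let $y\leqslant t^{3/2}$, and let $y_j\in[0,y]$ be integers. Uniformly in these choices, the quantity
\[
\bP\big(\cE_t,\ T_{\lceil y+\sqrt t\rceil}\leqslant(1-\varepsilon)t,\ \text{and for no $j\in\mathcal J$ is there an infected particle at $y_j$ at time $t_j$}\big)
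\]
is negligible.
\end{lemma}

\begin{lemma}\label{l:renewal}
Under $\PP$, there are random times $0=\tau_0<\tau_1<\tau_2<\cdots$ with the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item The paths $(r_{\tau_k+s}-r_{\tau_k})_{0\leqslant s\leqslant\tau_{k+1}-\tau_k}$, $k\geqslant0$, are independent, and those with $k\geqslant1$ have the same law.
\item The probability that the duration or the diameter of the $k$-th path exceeds $t$ is negligible in $t$.
\item We have $r_{\tau_2}-r_{\tau_1}>\alpha(\tau_2-\tau_1)$, and the law of $\tau_2-\tau_1$ has no atom.
\end{enumerate}
\end{lemma}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:shape}}

\begin{proof}[Proof of Theorem \ref{t:main}]
Set
\[
v=\frac{\EE[r_{\tau_2}-r_{\tau_1}]}{\EE[\tau_2-\tau_1]},\qquad
\kappa^2=\frac{\EE\big[(r_{\tau_2}-r_{\tau_1}-v(\tau_2-\tau_1))^2\big]}{\EE[\tau_2-\tau_1]} .
\]
Both are finite by (ii), and $v\geqslant\alpha$ by (iii). Since $r$ takes integer values, (iii) also shows that the variable squared in the second formula has no atom. Hence $\kappa>0$.

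By (ii), outside an event of negligible probability, the first $n$ paths have durations and diameters at most $n^{1/4}$. Truncation at this level and Hoeffding's inequality show that $\tau_n/n$ and $r_{\tau_n}/n$ deviate from their limits by a fixed amount with negligible probability. This yields \eqref{e:dev}, and the Borel--Cantelli lemma yields the almost sure convergence. Finally, apply Donsker's theorem to $r_{\tau_k}-v\tau_k$. The number of $\tau_k$ in $[0,t]$ is asymptotic to $t/\EE[\tau_2-\tau_1]$, and the oscillation within each of the first $Cn$ paths is $o(\sqrt n)$. The invariance principle follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:shape}]
The inclusion $V_t\subseteq I_t^{-\delta}$ follows from Theorem \ref{t:main} and its reflected version. Fix $\delta<\min(v,v')$, and fix $\varepsilon$ with $\varepsilon\max(v,v')<\delta/4$. Let $w$ be a deterministic path that stays in $I_t^{\delta/2}$ during $[0,t]$. It is nonnegative at half of the times $t_j$, or nonpositive at half of them. By reflection, consider the first case. Apply Lemma \ref{l:hide} with $y_j=w(t_j)$ and $y=(v-\delta/2)t$, together with Lemma \ref{l:ballistic} and \eqref{e:dev}. The probability that $w$ meets no infected particle before time $t$ is then negligible, uniformly in $w$.

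Use this for constant paths and, through the Mecke formula, for the free trajectories that visit $I_{t+1}^\delta$ during $[t,t+1]$. The latter have measure $O(t)$, and those among them that leave $I_t^{\delta/2}$ during $[0,t]$ have negligible measure. The Borel--Cantelli lemma along integer $t$ concludes the proof.
\end{proof}

\subsection{Lower bounds: proof of Lemmas \ref{l:ballistic} and \ref{l:hide}}\label{ss:lower}

\subsubsection{Estimate for one block}

A \emph{block} is an interval $[x,x+\ell)$ with $\ell$ dyadic and $x\in\ell\Z$. It is \emph{slow} if $T_{x+\ell}-T_x>\psi(\ell)$, and \emph{initial} if $x\leqslant0$. The pair $(x,\ell)$ is \emph{regular} if
\[
T_x-T_{x-y}\leqslant8\psi(y)\quad\text{for all integers }y\geqslant\ell .
\]
A block is \emph{bad} if it is slow, it is not initial, and $(x,\ell)$ is regular. Set $\beta=\mu/(80R)$. Let $\mathrm{Crowd}(x,\ell)$ be the event that at time $T_x$, at least $\beta\ell$ particles infected before $T_x$ lie in $[x-\ell,x+R]$.

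\begin{lemma}\label{l:block}
There is a dyadic $L$, not depending on $\alpha$, such that for all dyadic $\ell\geqslant L$ and all $x\geqslant\ell$ in $\ell\Z$,
\begin{align}
\bP\big((x,\ell)\text{ is regular},\ \mathrm{Crowd}(x,\ell)^c\ \big|\ \cF_{T_{x-\ell}}\big)&\leqslant e^{-\beta\ell},\label{e:crowd}\\
\bP\big([x,x+\ell)\text{ is bad}\ \big|\ \cF_{T_{x-\ell}}\big)&\leqslant e^{-\sqrt\ell}.\label{e:bad}
\end{align}
\end{lemma}

\begin{proof}
Write $T=T_{x-\ell}$ and $u=w-w(T)$. Let $\cC$ be the set of particles such that $w(T)\in[x-5\ell/8,x-3\ell/8]$ and
\begin{equation}\label{e:envelope}
\max_{|s-T|\leqslant8\psi(2y)}|u(s)|\leqslant y/8\ \text{ for all dyadic }y\geqslant\ell,\qquad\max_{s\leqslant8\psi(\ell)}|w'(s)|\leqslant\ell/8 .
\end{equation}
By Fact \ref{f:rw}, the pair $(u,w')$ violates \eqref{e:envelope} with probability at most $C\sum_ye^{-c\sqrt{\log y}}$, the sum being over dyadic $y\geqslant\ell$. This is less than $1/2$ if $L$ is large.

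\smallskip\noindent\emph{Step 1: $\cC$ is unexplored.}
Regularity implies the $\cF_T$-measurable event that $T-T_{x-y}\leqslant8\psi(y)$ for all $y\geqslant\ell$. We show that $\cC\subseteq\cU_T$ on this event. Given $s\leqslant T$, let $y\geqslant\ell$ be the smallest dyadic number with $T-s\leqslant8\psi(2y)$. A particle of $\cC$ has $w(s)\geqslant x-3y/4>x-y$. If $y=\ell$, then $s\leqslant T_{x-y}$. If $y>\ell$, then $T-s>8\psi(y)$, and so $s<T_{x-y}$. In both cases, $r_s<x-y$ when $0\leqslant s<T$, and $\alpha s\leqslant x-y$ when $s\leqslant0$. So the particle lies in $\cW_\alpha$ and stays to the right of the front before $T$.

\smallskip\noindent\emph{Step 2: many particles of $\cC$ are infected.}
Work on the event of Step 1. Let $N$ be the number of particles of $\omega\cap\cC$ infected before $T_x$, and let $M=\mu\m(\cC\setminus\cU_{T_x})$. Put $M_0=\mu\m(\cC)$. We use Lemma \ref{l:expl} twice. Given $\cF_T$, the variable $|\omega\cap\cC|$ is Poisson with mean $M_0$. Given $\cF_{T_x}$ and the marks of the particles infected before $T_x$, the variable $|\omega\cap\cC|-N$ is Poisson with mean $M_0-M$. Computing the mean of $2^{-|\omega\cap\cC|}$ in these two ways gives
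\begin{equation}\label{e:mart}
\bE\big[2^{-N}e^{M/2}\,\big|\,\cF_T\big]=1 .
\end{equation}

Suppose that $(x,\ell)$ is regular, so that $T_x-T\leqslant8\psi(\ell)$, and let $(u,w')$ satisfy \eqref{e:envelope}. On $[T,T_x)$, the function $r_s-u(s)$ starts below $x-\ell+R$ and ends at or above $x-R-\ell/8$. Its upward jumps are at most $2R$. It therefore takes at least $\lfloor\ell/(8R)\rfloor$ values $z$ in $[x-5\ell/8,x-3\ell/8]$. For each of them, the free trajectory $z+u$ meets the front. Hence $M\geqslant\frac\mu2\lfloor\ell/(8R)\rfloor\geqslant4\beta\ell$.

By \eqref{e:mart}, the conditional probability that $(x,\ell)$ is regular and $N<\beta\ell$ is at most $2^{\beta\ell}e^{-2\beta\ell}\leqslant e^{-\beta\ell}$. If $(x,\ell)$ is regular, the $N$ particles lie in $[x-7\ell/8,x+R]$ at time $T_x$, by \eqref{e:envelope}. This proves \eqref{e:crowd}.

\smallskip\noindent\emph{Step 3: one of them crosses the block.}
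Given $\cF_{T_x}$, on $\mathrm{Crowd}(x,\ell)$, the block is slow with probability at most $\exp(-\beta\ell^{99/100})$, by \eqref{e:sprint} with $K=2$. Together with \eqref{e:crowd}, this gives \eqref{e:bad} for large $L$.
\end{proof}

We enlarge $L$ so that $L\geqslant8$ and $8\ell^2e^{-\sqrt\ell}\leqslant1$ for $\ell\geqslant L$. We then set $\alpha=1/(32L)$. Fix a dyadic $\ell_*\geqslant L$ such that $y/\alpha\leqslant\psi(y)$ for $y\geqslant\ell_*$.

\subsubsection{From blocks to all scales}

Let $\ell\geqslant\ell_*$ be dyadic. If $T_\ell\leqslant\psi(\ell)$, then $T_\ell-T_{\ell-y}\leqslant\psi(\ell)+y/\alpha\leqslant2\psi(y)$ for $y\geqslant\ell$, so $(\ell,\ell)$ is regular. Consequently,
\begin{equation}\label{e:double}
T_\ell\leqslant\psi(\ell)\ \text{ and }\ [\ell,2\ell)\text{ is not bad}\quad\Longrightarrow\quad T_{2\ell}\leqslant\psi(2\ell).
\end{equation}
Put $\bar n=\ell_t^8$. Let $\cE_t^+$ be the event that $\cE_t$ holds and $[0,\bar n)$ contains no bad block of length at least $\ell_t$. By \eqref{e:bad}, $\bP(\cE_t\setminus\cE_t^+)$ is negligible. Let $b_\ell(n)$ be the number of bad blocks of length $\ell$ in $[0,n)$.

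\begin{lemma}\label{l:scales}
Suppose that $\ell_t\geqslant\ell_*$ and that $\cE_t^+$ holds. Then $(x,\ell)$ is regular whenever $0<x\leqslant\bar n$ and $\ell\geqslant\ell_t$ is dyadic. Moreover, for every dyadic $n\in[\ell_t,\bar n]$,
\begin{equation}\label{e:sum}
T_n\leqslant Ln+16\ell_t^2+28\sum_{L\leqslant\ell<\ell_t}\ell^2b_\ell(n),
\end{equation}
where the sum is over dyadic $\ell$.
\end{lemma}

\begin{proof}
We only consider blocks of length at least $L$ that lie in $(-\infty,\bar n)$. No initial block of length at least $\ell_t$ is slow. This follows from the choice of $\ell_*$ for $x<0$, and from \eqref{e:double} for $x=0$. In particular, $T_{\bar n}\leqslant\psi(\bar n)$.

Suppose that $0<x\leqslant\bar n$ and that $(x,\ell)$ is not regular, say $T_x-T_{x-y}>8\psi(y)$ with $y\geqslant\ell$. Let $\ell'$ be the dyadic number in $(y,2y]$. Then $\ell'\geqslant2\ell$ and $T_x-T_{x-y}>2\psi(\ell')$. We have $\ell'\leqslant\bar n$, since otherwise $T_x-T_{x-y}\leqslant T_{\bar n}+\ell'/\alpha\leqslant2\psi(\ell')$. Hence one of the at most two blocks of length $\ell'$ that meet $[x-y,x)$ is slow.

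A slow block that is neither bad nor initial thus lies in the $\frac32\ell'$-neighbourhood of a slow block of some length $\ell'$ at least twice its own. Iterating, we reach a slow block that is bad or initial, which we call its \emph{root}. A block that is slow and bad or initial is its own root. If the root has length $\ell^\circ$, the original block has length at most $\ell^\circ$ and lies in the $3\ell^\circ$-neighbourhood of the root. On $\cE_t^+$, every root has length less than $\ell_t$, and so does every slow block. By the previous paragraph, this proves the regularity claim.

The blocks of length $L$ in $[0,n)$ that are not slow contribute at most $(n/L)\psi(L)\leqslant Ln$ to $T_n$. The others are covered by the slow blocks that are maximal for inclusion. These are disjoint, and their roots lie in $(-\infty,n)$. A maximal slow block of length $\ell$ is crossed in time at most $\psi(2\ell)\leqslant4\ell^2$, because the block of length $2\ell$ containing it is not slow. Those with a given bad root of length $\ell^\circ$ have total length at most $7\ell^\circ$, so they contribute at most $28(\ell^\circ)^2$. Those with an initial root lie in $[0,4\ell_t)$, so they contribute at most $16\ell_t^2$.
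\end{proof}

\begin{proof}[Proof of Lemma \ref{l:ballistic}]
Let $t$ be large and let $n$ be dyadic with $t/(8L)<n\leqslant t/(4L)$. Then $n>4\alpha t$. Whether $[x,x+\ell)$ is bad is determined by $\cF_{T_{x+\ell}}$. Split the blocks of length $\ell$ according to the parity of $x/\ell$. By \eqref{e:bad} and the exponential Markov inequality,
\[
\bP\big(b_\ell(n)>n\ell^{-3}\big)\leqslant2\exp\big(-n\ell^{-3}/2+2ne^{-\sqrt\ell}/\ell\big)\leqslant2e^{-n\ell^{-3}/4}.
\]
The sum of these bounds over dyadic $\ell\in[L,\ell_t)$ is negligible. Outside these events, on $\cE_t^+$, \eqref{e:sum} gives
\[
T_n\leqslant Ln+16\sqrt t+56n/L\leqslant2Ln\leqslant t/2 .
\]
Except with negligible probability, the particle at the front at time $T_n$ moves by less than $\alpha t$ during the next $t+1$ units of time. Hence \eqref{e:ballistic} is negligible.

We now bound $\PP(T_\ell>\psi(\ell))$. Condition on the path $W$ of the seed. Every particle whose free trajectory meets $W$ during $[0,\ell)$ is infected before time $\ell$. The number of such particles is Poisson. Its mean is $\mu$ times the expected number of values taken by $W-u$ on $[0,\ell)$, where $u$ is a $q_H$-walk. By Jensen's inequality, this mean is at least $\mu\sup_{s<\ell}|W(s)|/(2R)$. By Fact \ref{f:rw}(b) and Lemma \ref{l:upper}, outside an event of negligible probability, at least $c\ell^{1/4}$ particles infected before time $\ell$ lie in $[-C\ell,C\ell]$ at that time. By \eqref{e:sprint}, one of them reaches $[\ell,\infty)$ by time $\ell+\psi(\ell)/2\leqslant\psi(\ell)$, except with probability $\exp(-c\ell^{1/4-1/100})$. So $\PP(\cE_t^c)$ is negligible.

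Finally, applying \eqref{e:sprint} to the seed gives $\PP_\alpha(T_\ell\leqslant\psi(\ell))\geqslant\ell^{-1/100}$. For a large dyadic $\ell$, this exceeds $\sum_{j\geqslant0}\exp(-\sqrt{2^j\ell})$. The last claim now follows from \eqref{e:bad} and \eqref{e:double}.
\end{proof}

\subsubsection{No survivors}

\begin{proof}[Proof of Lemma \ref{l:hide}]
Let $\ell$ be the dyadic number in $(\sqrt t/2,\sqrt t]$. For $j\in\mathcal J$, let $x_j\in\ell\Z$ satisfy $x_j-\ell\leqslant y_j<x_j$. Then $\ell\leqslant x_j\leqslant y+\sqrt t\leqslant\bar n$ for large $t$. By Lemma \ref{l:scales} and \eqref{e:crowd}, on $\cE_t$ all the events $\mathrm{Crowd}(x_j,\ell)$ hold, up to an event of negligible probability.

Condition on $\cF_{T_{x_j}}$, and suppose that $\mathrm{Crowd}(x_j,\ell)$ holds and $T_{x_j}\leqslant(1-\varepsilon)t$. By Fact \ref{f:rw}(a), each of the $\beta\ell$ particles is within distance $t^{1/4}$ of $y_j$ at time $t_{j-1}$ with probability at least $ct^{-1/4}$, independently of the others. Let $\mathrm{Near}_j\in\cF_{t_{j-1}}$ be the event that at least $c't^{1/4}$ particles infected before $t_{j-1}$ are this close to $y_j$ at that time. For a small $c'>0$, it fails with negligible conditional probability.

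Given $\cF_{t_{j-1}}$, on $\mathrm{Near}_j$, each of these particles is at $y_j$ at time $t_j$ with probability at least $ct^{-1/4}$, again by Fact \ref{f:rw}(a). So at least one of them is there with probability at least $c$. By successive conditioning, the probability that all the $\mathrm{Near}_j$ hold and all these trials fail is at most $(1-c)^{|\mathcal J|}$.
\end{proof}

\section{Coalescence of fronts: proof of Lemma \ref{l:renewal}}\label{s:coal}

\subsection{Setup of the proof}

For a one-sided system, define
\[
D=\inf\{t\geqslant0:\ r_t\leqslant\alpha t-1,\text{ or a particle healthy at time $t$ has }w(t)\leqslant\alpha t-1\},\qquad G=\{D=\infty\}.
\]
For a mark $w'$, put $\Xi=\sup_{s\geqslant0}(w'(s)-\alpha s)\geqslant0$. Since the kernels are centred, we can fix $\theta>0$ such that $e^{\theta(W(s)-\alpha s)}$ is a supermartingale both for $q_H$-walks and for $q_I$-walks. For such walks,
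\begin{equation}\label{e:theta}
P\Big(\sup_{s\geqslant0}(W(s)-\alpha s)\geqslant a\Big)\leqslant e^{-\theta a}.
\end{equation}

A time $S>0$ is a \emph{ladder time} if $r_S-\alpha S>\sup_{s<S}(r_s-\alpha s)$. At such a time one infected particle, the \emph{leader}, jumps to $r_S$. All other particles infected before $S$ are at distance at least $1$ to its left. Bounded time intervals contain finitely many ladder times. In a one-sided system we also count $0$ as a ladder time, with the seed as leader. Define
\[
\Lambda_S(s)=r_S+\alpha(s-S),\qquad\cV_S=\{\pi:\ w(s)>\Lambda_S(s)\text{ for all }s\leqslant S\}.
\]
Then $\cV_S\subseteq\cU_S$. For ladder times $S<S'$, the difference $\Lambda_{S'}-\Lambda_S$ is a positive constant, and $\cV_{S'}\subseteq\cV_S$.

The \emph{auxiliary system} $\omega^S$ is obtained by keeping the particles of $\cV_S$, taking the future of the leader as seed, and moving $(r_S,S)$ to the origin. All other particles, including the original seed unless it is the leader, are called \emph{$S$-old}. Let $\cH_S$ be generated by $\cF_S$ and the complete free trajectories and marks of the $S$-old particles, the path of the seed being regarded as its mark. Lemma \ref{l:expl} gives the following.

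\begin{fact}\label{f:indep}
Let $S$ be a stopping time of the front that is a ladder time whenever it is finite. On $\{S<\infty\}$, the conditional law of $\omega^S$ given $\cH_S$ is $\PP_\alpha$.
\end{fact}

The \emph{reach} of an $S$-old particle is defined as
\[
\sup_{s\geqslant S}\big(X(s)-\Lambda_S(s)\big)\quad\text{if it is infected before $S$},\qquad
\sup_{s\geqslant S}\big(w(s)-\Lambda_S(s)\big)+\Xi\quad\text{otherwise},
\]
where $X$ is its position. Whatever its infection time, a particle of reach $a$ is never to the right of $\Lambda_S+a$ after time $S$. If moreover $S'>S$ and $a<\Lambda_{S'}-\Lambda_S$, then
\begin{equation}\label{e:reach}
\text{the particle is $S'$-old, and its reach at $S'$ is at most }a-(\Lambda_{S'}-\Lambda_S).
\end{equation}
Let $\Safe_S$ be the event that all $S$-old particles have reach at most $-1$. Let $F(S)$ be the first time $t\geqslant S$ at which the front, or a particle of $\omega\cap\cV_S$ healthy at time $t$, is at a position at most $\Lambda_S(t)-1$. In a one-sided system, $\Safe_0$ always holds and $F(0)=D$.

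\begin{lemma}[Coalescence]\label{l:coal}
On $\Safe_S$, we have $F(S)=S+D(\omega^S)$. During $[S,F(S))$, the particles of $\omega^S$ evolve in the full system as they do in $\omega^S$ alone, and the two fronts coincide up to the translation. A time $S'\in(S,F(S))$ is a ladder time if and only if $S'-S$ is one for $\omega^S$. In that case, the event $\Safe$ and the auxiliary system at this time are the same for both systems.
\end{lemma}

\begin{proof}
The old particles never go to the right of $\Lambda_S-1$. Before $F(S)$, the healthy particles of $\cV_S$ are strictly to the right of this line, so no old particle meets them. They can only be infected by the leader or by one another. Also, the front of the full system is to the right of the line exactly when the auxiliary front is, and then they agree. This proves the first two sentences, and the statement on ladder times. By \eqref{e:reach}, the $S$-old particles satisfy the condition in $\Safe_{S'}$ automatically. The last sentence follows.
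\end{proof}

\begin{lemma}\label{l:meas}
Let $S\leqslant S''\leqslant S'$ be ladder times. The event $\{F(S)>S''\}$ is determined by $\cH_{S'}$. So is the event that all $S$-old particles have reach at most $a$, provided that $S=S'$ or $a<\Lambda_{S'}-\Lambda_S$. In particular, $\Safe_S$ is determined by $\cH_{S'}$.
\end{lemma}

\begin{proof}
The first event involves the front up to time $S'$, and particles whose free trajectory has been to the left of $\Lambda_S$ by then. These are not in $\cV_{S'}$, so $\cH_{S'}$ contains their history up to $S'$. For the second event, assume $S<S'$. If the leader at $S'$ is $S$-old, which can be read from $\cF_{S'}$, the event fails by \eqref{e:reach}. Otherwise every $S$-old particle is $S'$-old.
\end{proof}

\subsection{Traps}

We think of a ladder time $S$ with $\omega^S\in G$ as a trap. We first show that this has positive probability, and that when $G$ fails it tends to fail early.

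\begin{proposition}\label{p:trap}
The quantity $\PP_\alpha(t<D<\infty)$ is negligible, and $\PP_\alpha(G)>0$.
\end{proposition}

\begin{proof}
Let $\mathcal B_t$ be the set of particles with $w(t)>\alpha t-1$ and $w(s)\leqslant\alpha s-1$ for some $s\in(t,t+1]$. Let $\mathrm{Fail}_t$ be the event that the front is below $3\alpha t$ at some time in $[t,t+1]$, or that some particle of $\omega\cap\mathcal B_t$ is healthy at time $t$. We claim that
\begin{equation}\label{e:fail}
\PP_\alpha(\cE_t\cap\mathrm{Fail}_t)\text{ is negligible.}
\end{equation}
The front is handled by Lemma \ref{l:ballistic}. We have $\m(\mathcal B_t)\leqslant C$, and the particles of $\mathcal B_t$ whose free trajectory leaves $[0,2\alpha t]$ during $[0,t]$ have negligible measure. To each other free trajectory, apply Lemma \ref{l:hide} with $\varepsilon=1/2$, $y=2\alpha t$ and $y_j=w(t_j)$. The condition on $T_{\lceil y+\sqrt t\rceil}$ is supplied by Lemma \ref{l:ballistic}. A particle that is healthy at time $t$ has no influence on $\cE_t$, so the Mecke formula gives \eqref{e:fail}.

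For large $t$,
\begin{equation}\label{e:start}
\{r_s>\alpha s-1\text{ for all }s\leqslant t\}\subseteq\{T_{\ell_t}\leqslant\ell_t/\alpha\}\subseteq\cE_t .
\end{equation}
Hence $\{t<D\leqslant t+1\}\subseteq\cE_t\cap\mathrm{Fail}_t$. Summing \eqref{e:fail} proves the first claim.

By Lemma \ref{l:ballistic}, \eqref{e:fail} and the Borel--Cantelli lemma, with positive probability $\mathrm{Fail}_t$ occurs for only finitely many integers $t$. On this event, the front is eventually to the right of the line $\alpha s$, and only finitely many particles ever reach the line $\alpha s-1$ while healthy. Each of these is eventually infected, since its free trajectory meets the seed by recurrence. So there is a constant $K$ such that, with positive probability, the front and all healthy particles stay strictly to the right of $\alpha s-K$ at all times $s$. Call this event $G_K$.

Choose $z>0$ with $q_I(z)>0$, and an integer $k\geqslant1$ with $kz\geqslant K$. Require that the first $k$ jumps of the seed equal $z$, and that the last one occurs at a time $\zeta<1/\alpha$. Require also that every particle of $\omega$ satisfies $w(s)>kz+\alpha(s-\zeta)$ for all $s\leqslant\zeta$. This excludes a subset of $\cW_\alpha$ of bounded measure, so the two requirements have positive probability. On this event, no particle is infected up to time $\zeta$, and $D>\zeta$. The system seen from $(kz,\zeta)$ then has conditional law $\PP_\alpha$. If it lies in $G_K$, then $D=\infty$, because $kz-\alpha\zeta-K>-1$.
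\end{proof}

\subsection{Density of good levels}

For integers $h\geqslant1$, let $S_h=\inf\{t:r_t-\alpha t\geqslant Rh\}$. When finite, these are distinct ladder times, and
\begin{equation}\label{e:gap}
\Lambda_{S_h}-\Lambda_{S_g}>R(h-g-1)\qquad\text{for }h>g .
\end{equation}
We measure the crowding of the front by
\[
Y_h=\sum e^{-\theta(r_{S_h}-X(S_h))},
\]
where $X$ runs over the positions of the $S_h$-old particles infected before $S_h$. This variable is $\cF_{S_h}$-measurable.

\begin{lemma}\label{l:density}
There is a constant $K_0$ such that $\bP(\cE_{Rn/\alpha}\setminus\mathcal Y_n)$ is negligible in $n$, where
\[
\mathcal Y_n=\Big\{S_{2n}\leqslant Rn/\alpha,\ \sum_{h\leqslant2n}Y_h\leqslant K_0n\Big\}.
\]
\end{lemma}

\begin{proof}
The bound on $S_{2n}$ follows from Lemma \ref{l:ballistic} at time $t=Rn/\alpha$. Consider a particle infected at time $\sigma$, and put $a=w(\sigma)-\alpha\sigma$. It contributes to $Y_h$ only if $\sigma<S_h$, which forces $Rh>a$. Its contribution is then at most $\min(1,e^{\theta(a+\Xi-Rh)})$. Its total contribution to $\sum_hY_h$ is thus at most $\Xi+C$. The same holds for the seed.

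By Lemma \ref{l:upper}, outside an event of negligible probability, every particle infected before time $Rn/\alpha$ has a free trajectory that visits $[-Cn,Cn]$ by that time. Such particles form a deterministic set of $\m$-measure $O(n)$. The sum of $\Xi+C$ over the points of $\omega$ in this set is compound Poisson, and $\Xi$ has an exponential tail by \eqref{e:theta}. A Chernoff bound finishes the proof.
\end{proof}

We call the level $h$ \emph{good} if $S_h<\infty$ and $Y_h\leqslant2K_0$. On $\mathcal Y_n$, at least $n/2$ levels in $[1,n]$ are good.

\subsection{Falling into a trap}

Fix an integer $m\geqslant2$. Define the following events, which include the finiteness of the ladder times they involve:
\begin{align*}
\Coal_h&=\Safe_{S_h}\cap\{\omega^{S_h}\in G\},\\
\Coal'_h&=\Safe_{S_h}\cap\{S_{h+m}<F(S_h)\},\\
\Calm_g&=\{\text{all $S_g$-old particles have reach at most }m-2\}.
\end{align*}
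On $\Coal_h$, the front follows the auxiliary front forever. The event $\Coal'_h$ approximates $\Coal_h$, and is determined by $\cH_{S_{h+m}}$. By \eqref{e:start} and Lemma \ref{l:ballistic}, $r_t-\alpha t\to\infty$ $\PP_\alpha$-almost surely on $G$. Hence $\Coal_h\subseteq\Coal'_h$ up to a null set.

The next lemma takes the place of monotonicity.

\begin{lemma}\label{l:gamma}
There is $\gamma>0$, not depending on $m$, such that for $h\geqslant g+m$, on the event that $h$ is good and $\Calm_g$ holds,
\begin{equation}\label{e:gamma}
\bP\big(\Coal_h\,\big|\,\cF_{S_h}\vee\cH_{S_g}\big)\geqslant\gamma .
\end{equation}
Moreover, $\bP(\Calm_g^c\,|\,\cF_{S_g})\leqslant C(1+Y_g)e^{-cm}$ on $\{S_g<\infty\}$.
\end{lemma}

\begin{proof}
We first estimate reaches at a ladder time $S$, given $\cF_S$. Consider a particle outside $\cV_S$ with $w(S)=r_S+z$. Its free trajectory has touched the half-plane to the left of $\Lambda_S$ by time $S$. By \eqref{e:theta}, this has probability at most $\min(1,e^{-\theta z})$. Independently, if it is healthy at time $S$, its reach exceeds $a$ with probability at most $\min(1,Ce^{-\theta(a-z)/2})$. We sum over $z$ and use Lemma \ref{l:expl}. For $a\geqslant-1$, the number of healthy $S$-old particles with reach greater than $a$ is Poisson, with mean at most $Ce^{-ca}$.

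An infected $S$-old particle at distance $k\geqslant1$ from the front has reach $\Xi'-k$, where $\Xi'$ is an independent copy of $\Xi$. These two estimates and \eqref{e:theta} give the bound on $\Calm_g^c$. Next, $P(\Xi=0)\geqslant c$: ask the walk to make no jump before time $1/\alpha$, and then use \eqref{e:theta}. Therefore
\[
P(\Xi'-k\leqslant-1)\geqslant\max\big(c,\,1-e^{-\theta(k-1)}\big)\geqslant\exp(-Ce^{-\theta k}).
\]

We now prove \eqref{e:gamma}. On $\Calm_g$, by \eqref{e:reach} and \eqref{e:gap}, every $S_g$-old particle is $S_h$-old with reach at most $-1$. The $\sigma$-field $\cH_{S_g}$ adds to $\cF_{S_h}$ only information about these particles. By Lemma \ref{l:expl}, the following three objects are conditionally independent and unaffected by that information:
\begin{itemize}[nosep]
\item the futures of the other $S_h$-old particles infected before $S_h$;
\item the healthy particles in $(\cU_{S_h}\cap\cV_{S_g})\setminus\cV_{S_h}$;
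\item the auxiliary system $\omega^{S_h}$.
\end{itemize}
The left side of \eqref{e:gamma} is thus at least $e^{-CY_h}\,e^{-C}\,\PP_\alpha(G)$. We conclude with Proposition \ref{p:trap} and $Y_h\leqslant2K_0$.
\end{proof}

\begin{proposition}\label{p:fall}
The probability under $\bP$ that $\cE_{Rn/\alpha}$ holds, but $\Coal_h$ holds for no $h$ with $S_h\leqslant Rn/\alpha$, is negligible in $n$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:density}, we may work on $\mathcal Y_n$. Take $m=\lfloor\sqrt n\rfloor$ and $J=\lfloor n/(4m)\rfloor$. Let $h_1$ be the first good level. Put $g_j=h_j+m$, and let $h_{j+1}$ be the first good level that is at least $g_j+m$. The intervals $[h_j,h_j+2m)$ cover all good levels, so $h_J\leqslant n$ on $\mathcal Y_n$. Set
\[
B_j=\bigcap_{i\leqslant j}\Big(\{h_i\leqslant n\}\cap(\Coal'_{h_i})^c\cap\Calm_{g_i}\Big).
\]
By Lemma \ref{l:meas} and \eqref{e:gap}, $B_j\cap\{g_j=g\}\in\cH_{S_g}$. Also, $\{h_{j+1}=h\}\in\cF_{S_h}$. Summing \eqref{e:gamma} over $g$ and $h$, and using $\Coal_h\subseteq\Coal'_h$, we get $\bP(B_{j+1})\leqslant(1-\gamma)\bP(B_j)$. So $\bP(B_J)$ is negligible.

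On $\mathcal Y_n\setminus B_J$, either $\Calm_g$ fails for some $g\leqslant2n$, or $\Coal'_h$ holds for some $h\leqslant n$. The first case has negligible probability by Lemma \ref{l:gamma}, since $Y_g\leqslant K_0n$ on $\mathcal Y_n$.

It remains to bound $\bP(\Coal'_h\setminus\Coal_h)$. On this event, Lemma \ref{l:coal} and \eqref{e:gap} show that $D(\omega^{S_h})$ is finite, and that the auxiliary front passes $m-1$ before that time. By Fact \ref{f:indep}, for any $c_1>0$,
\[
\bP(\Coal'_h\setminus\Coal_h)\leqslant\PP_\alpha(T_{m-1}\leqslant c_1m)+\PP_\alpha(c_1m<D<\infty).
\]
For small $c_1$, both terms are negligible, by Lemma \ref{l:upper} and Proposition \ref{p:trap}. A union bound over $h\leqslant n$ completes the proof.
\end{proof}

\subsection{Renewal times}

One would like to cut the front at the first level where $\Coal_h$ holds. This does not give independent pieces. Whether an earlier attempt succeeds can depend on the particles of $\omega^{S_h}$, which may or may not infect a healthy particle left behind before it crosses the earlier line. We therefore weaken the notion of success.

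\begin{definition}
For ladder times $S<S'$, write $S\to S'$ if $\Safe_S$ and $\Safe_{S'}$ hold and $S'<F(S)$. A ladder time $S$ is a \emph{renewal time} if there is an infinite chain $S\to S^{(1)}\to S^{(2)}\to\cdots$. For a one-sided system, $G^*$ is the event that $0$ is a renewal time.
\end{definition}

\begin{lemma}\label{l:chain}
\begin{enumerate}[label=(\roman*),nosep]
\item A ladder time $S$ is a renewal time if and only if $\Safe_S$ holds and $\omega^S\in G^*$. In that case, at all times after $S$, the front coincides with the translated front of $\omega^S$ and is to the right of $\Lambda_S-1$.
\item Let $S$ be a renewal time and $S'<S$ a ladder time. Then $S'$ is a renewal time if and only if there is a finite chain from $S'$ to $S$. The existence of such a chain is determined by $\cH_S$.
\item We have $\PP_\alpha(G\setminus G^*)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{l:coal}, $S\to S'$ holds if and only if $\Safe_S$ holds and $0\to S'-S$ in $\omega^S$. In that case the two systems have the same auxiliary system at the end of the link, and their fronts agree along it. Apply this to the links of a chain one after the other. The times of an infinite chain tend to infinity, and the corresponding lines move to the right. This gives (i).

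(ii) A finite chain from $S'$ to $S$ extends to an infinite one. Conversely, take an infinite chain starting at $S'$, and let $S^{(i)}\to S^{(i+1)}$ be its link with $S^{(i)}<S\leqslant S^{(i+1)}$. Then $S<F(S^{(i)})$ and $\Safe_S$ holds, so $S^{(i)}\to S$. The last assertion follows from Lemma \ref{l:meas}.

(iii) By \eqref{e:start} and Proposition \ref{p:fall}, almost surely on $G$ there is $h$ such that $\Coal_h$ holds. Then $0\to S_h$, because $F(0)=\infty$, and $\omega^{S_h}\in G$. By Fact \ref{f:indep}, almost surely no auxiliary system falls in the exceptional null set. The argument can therefore be repeated indefinitely, and Lemma \ref{l:coal} shows that it produces an infinite chain.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:renewal}]
By Proposition \ref{p:trap} and Lemma \ref{l:chain}(iii), $\PP_\alpha(G^*)>0$. Put $\QQ=\PP_\alpha(\,\cdot\,|\,G^*)$, and let $\tau$ be the first positive renewal time.

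By Lemma \ref{l:chain}(i) and (iii), almost surely $\tau\leqslant S_h$ on $\Coal_h$. Under $\PP$, the event $\cE_t$ fails with negligible probability. On $G^*$, it holds for all large $t$, by Lemma \ref{l:chain}(i) and \eqref{e:start}. Proposition \ref{p:fall} thus shows that $\PP(\tau>t)$ and $\QQ(\tau>t)$ are negligible. By Lemma \ref{l:upper}, the same is true with $\max_{s\leqslant\tau}|r_s|$ in place of $\tau$.

Let $S$ be the $i$-th positive ladder time. Let $E_i$ be the event that $S$ is finite, $\Safe_S$ holds, and no finite chain leads from an earlier positive ladder time to $S$. In a one-sided system, let $E_i'$ be the event that in addition a finite chain leads from $0$ to $S$. By Lemma \ref{l:chain}, both events belong to $\cH_S$, and
\[
\{\tau=S\}=E_i\cap\{\omega^S\in G^*\},\qquad G^*\cap\{\tau=S\}=E_i'\cap\{\omega^S\in G^*\}.
\]
Apply Fact \ref{f:indep} and sum over $i$. Under both $\PP$ and $\QQ$, the system $\omega^\tau$ has law $\QQ$ and is independent of the path $(r_s)_{0\leqslant s\leqslant\tau}$. After time $\tau$, the front is the translated front of $\omega^\tau$.

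Set $\tau_1=\tau$, let $\tau_2-\tau_1$ be the first positive renewal time of $\omega^{\tau_1}$, and continue in this way. Properties (i) and (ii) of Lemma \ref{l:renewal} follow. For (iii), $\tau$ is a positive ladder time, so $r_\tau>\alpha\tau$. It is also a jump time of an infected particle. Almost surely no such particle jumps at a given deterministic time, so $\tau$ has no atom under $\QQ$.
\end{proof}

\end{document}
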